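\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fy}{\mathfrak{y}}
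\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{The Lichnerowicz bound is asymptotically sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an isolated klt hypersurface singularity of dimension $n$ that is weighted homogeneous of degree $d$, with weights $a_0\le\dots\le a_n$ and index $I=\sum a_i-d$. By a theorem of Gauntlett, Martelli, Sparks and Yau, its link can be Sasaki--Einstein for these weights only if $I\le na_0$. We prove that
\[I\le\Big(1-\frac{26a_n}{d}\Big)na_0\]
is sufficient, for all weights and all equations. The error term is optimal up to the constant. This computes the normalized volumes of these singularities. The same proof shows that every smooth Fano hypersurface of degree at least $26$ is K-stable.
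\end{abstract}

\maketitle

\section{Introduction}

The general theory of the normalized volume of a klt singularity \cite{Li18} is by now well developed, a recent addition being the finite degree formula of \cite{Liu26}. Computing this invariant is a different matter. It amounts to deciding whether a Fano cone is K-semistable, and this is hard even for the simplest cones.

Let $n\ge3$, and let $F\in\CC[x_0,\dots,x_n]$ be weighted homogeneous of degree $d$ for positive integer weights $a_0\le\dots\le a_n$. Assume that $Y=\{F=0\}$ has an isolated singularity at the origin and that the \emph{index} $I=\sum a_i-d$ is positive. The quotient of $Y\setminus\{0\}$ by $\Gm$ is a quasi-smooth hypersurface $X\subset\PP(a_0,\dots,a_n)$. Together with its orbifold divisor it is a log Fano pair $(X,\Delta_X)$. The \emph{Lichnerowicz bound} of \cite{GMSY07} says that
\[I\le na_0\]
is necessary for a Ricci-flat K\"ahler cone metric on $Y$ with these weights. It is also necessary for K-semistability.

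How far is this bound from being sufficient? The strict bound is sufficient for Brieskorn--Pham polynomials \cite{GK07,LST22}, where a finite cover reduces the question to a hyperplane arrangement. In general it is not sufficient \cite{KW21,CFST26}. For arbitrary weights and equations, the known results concern small index \cite{JK01,BGK05,ST24,CFST26}. When all weights are $1$, the question becomes the conjecture that smooth Fano hypersurfaces of degree $d\ge3$ are K-stable \cite[Problem~6]{XZ26}. After \cite{Fuj19,AZ22,AZ23}, the widest ranges known to us for this conjecture are $d\le4$ and $\dim X\le2d$; see \cite{LX26} and the references there.

In this paper, we show that the Lichnerowicz bound is sufficient up to a relative error of order $a_n/d$. We write $\delta$ for the stability threshold.

\begin{theorem}\label{thm:main}
If
\[I\le\Big(1-\frac{26a_n}{d}\Big)na_0,\]
then $(X,\Delta_X)$ is K-stable. In general,
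\[\min\Big\{1,\ \Big(1-\frac{26a_n}{d}\Big)\frac{na_0}{I}\Big\}<\delta(X,\Delta_X)\le\frac{na_0}{I}.\]
\end{theorem}

No generality is assumed for $F$, and no divisibility for the weights. The constant $26$ cannot be replaced by any constant less than $1$, however large $d/a_n$ is (Example~\ref{ex:sharp}). We deduce Theorem~\ref{thm:main} from the following estimate, whose error term disappears when the weights are equal.

\begin{theorem}\label{thm:precise}
Let $\theta_0$ be a real number with $0<\theta_0\le I/n$, $\theta_0<a_0$ and
\begin{equation}\label{eq:condition}
25\,a_0\,(a_n-\theta_0)\le(d-a_n)(a_0-\theta_0).
\end{equation}
Then $\delta(X,\Delta_X)>n\theta_0/I$. In particular, $(X,\Delta_X)$ is K-stable if
\begin{equation}\label{eq:stable}
I<na_0\qquad\text{and}\qquad 25\,a_0\,(na_n-I)\le(d-a_n)(na_0-I).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:volume}
Assume \eqref{eq:stable}, which holds whenever $I\le(1-26a_n/d)na_0$. Then the link of $Y$ admits a Sasaki--Einstein metric. Moreover, for every polynomial $G$ whose monomials all have weighted degree greater than $d$,
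\[\hvol\big(0,\{F+G=0\}\big)=\frac{d\,I^n}{a_0\cdots a_n}.\]
\end{corollary}

For $a_0=\dots=a_n=1$, condition \eqref{eq:stable} reads $d\ge26$. So every smooth Fano hypersurface of degree at least $26$ is K-stable, whatever its dimension. We have not optimized the constant. Condition \eqref{eq:condition} forces $d\ge26a_n$, and Theorem~\ref{thm:precise} says nothing about smaller degrees.

\subsection*{Sketch of the proof}

Suppose that $\delta(X,\Delta_X)$ is too small. We extend a valuation computing it to a valuation $w$ of the polynomial ring, and degenerate the \emph{ambient space} to $\Spec B$, where $B=\gr_w\CC[x_0,\dots,x_n]$. With a suitable boundary, this cone is K-semistable. The leading terms of the vector fields $\partial/\partial x_i$ generate an action of a vector group on it. Let $k$ be the dimension of a general orbit.

Averaging a valuation over a ball in this group, which we call \emph{thickening}, lowers its log discrepancy. Since $Y$ has an isolated singularity, we know how far one can thicken without lowering the value of $F$. If $k=1$, this destabilizes $\Spec B$ unless $F$ splits off as a coordinate, and $w$ can be chosen so that it does not.

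Suppose that $k\ge2$. By the invariance of K-semistability under finite crepant covers \cite{LZ22,Liu26}, foliations tangent to the boundary satisfy a slope inequality (Proposition~\ref{prop:slope}). A Chern class computation then shows that the leading terms of the $\partial F/\partial x_i$ have a common zero locus of codimension at most $k$. We thicken a valuation along this locus and study the distribution of its values on $B$. K-semistability forces this distribution to be concentrated, while the group action forces it to be spread out (Lemma~\ref{lem:spread}). The two estimates are incompatible under \eqref{eq:condition}.

Several tools come from earlier work. Thickening is Berkovich's way of deforming a point by a group action \cite[Chapter~6]{Ber90}, and we compute its log discrepancy with Temkin's K\"ahler seminorm \cite{Tem16}. Lemma~\ref{lem:adjunction} is a version for cones of the adjunction of Abban and Zhuang \cite{AZ22}. Slope inequalities for tangent sheaves are applied to hypersurfaces, in a different way, in \cite{LX26}. As in \cite{Liu26}, the proof has an analytic input, here \cite{DGP24}.

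\section{Preliminaries}

We work over $\CC$, and write $t_+=\max\{t,0\}$.

\subsection{Cones and valuations}

A \emph{cone} is a normal affine variety $C=\Spec B$ of dimension $N\ge2$, where $B$ is graded by $\QQ_{\ge0}$ with $B_0=\CC$, and where $\omega_B$ is free with a homogeneous generator $\Omega$. The grading defines an effective $\Gm$-action. A \emph{boundary} is a divisor $\Delta=\sum c_j\Div(h_j)$ with $c_j\in\QQ_{\ge0}$ and $h_j\in B$ homogeneous.

A \emph{valuation} will always mean a $\Gm$-invariant quasi-monomial real valuation of $\CC(C)$. It may be trivial, and it may take negative values on $B$. It is \emph{rational} if its values lie in $\QQ$. Inequalities between valuations are meant on $B$. The grading defines a valuation $\deg$, and $u+t\deg$ is a valuation for every valuation $u$ and $t\in\RR$. Exactly one of these translates is \emph{normalized}, meaning that it is nonnegative and vanishes on some nonconstant homogeneous element.

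A valuation $u$ extends to rational differential forms \cite{Tem16}. Choose an \emph{Abhyankar basis}, that is, elements $g_1,\dots,g_N\in\CC(C)$ whose initial forms are algebraically independent. Expand a form in exterior products of the $dg_i/g_i$, and take the least value of $u$ on the coefficients. On a log smooth model where $u$ is monomial, the $dg_i/g_i$ form a basis of the logarithmic $1$-forms over the valuation ring. Hence the definition does not depend on the basis, and $u(dg)\ge u(g)$ for all $g$. We set
\[A(u)=u(\Omega),\qquad A_\Delta(u)=A(u)-\sum c_ju(h_j).\]
For $u\ge0$ these are the usual log discrepancies, and $A_\Delta(u+t\deg)=A_\Delta(u)+tA_\Delta(\deg)$.

\subsection{The law of a filtration}

Let $\phi$ be the order function of a linearly bounded multiplicative graded filtration of $B$, for example a valuation. Take a homogeneous basis $(g_j)$ of $B$ adapted to the filtration. For $x>0$, choose $g_j$ with probability proportional to $e^{-x\deg g_j}$. As $x\to0$, the law of $x\phi(g_j)$ converges, with all its moments. The limit is the law of the concave transform of $\phi$ on an Okounkov cone of $B$, for the probability measure with density proportional to $e^{-\deg}$ \cite{BC11}.

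We call the limit the \emph{law} of $\phi$. We use $\EE$ and $\Pr$ accordingly, and put $S(\phi)=\EE\phi$. Then $S(u+t\deg)=S(u)+tN$. We need three elementary facts.
\begin{enumerate}[(L1)]
\item In each degree, the values of $\phi$ on an adapted basis dominate its values on any basis, after both are sorted. So any homogeneous basis gives a lower bound for the law of $\phi$.
\item Two filtrations have a common adapted basis. So if $\phi\ge\psi+\psi'$, then the law of $\phi$ stochastically dominates that of $\psi+\psi'$, for some coupling of the laws of $\psi$ and $\psi'$.
\item If $y_1,\dots,y_\ell\in B_M$ is a regular sequence, then $M$ times the $(y_1,\dots,y_\ell)$-adic order has the law of $\Gamma_\ell$, a sum of $\ell$ independent standard exponential variables.
\end{enumerate}
By Stirling's inequality,
\begin{equation}\label{eq:gamma}
\EE(\Gamma_\ell-\ell)_+=\EE(\ell-\Gamma_\ell)_+=\frac{\ell^{\ell+1}e^{-\ell}}{\ell!}\le\sqrt{\frac{\ell}{2\pi}}.
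\end{equation}

\subsection{K-semistability}

Let $(C,\Delta)$ be a klt cone. Its quotient is a log Fano pair $(E,\Delta_E)$ with $E=\Proj B$. If $L$ is the $\QQ$-divisor class given by the grading, then $-(K_E+\Delta_E)\sim_\QQ A_\Delta(\deg)L$. Normalized valuations correspond to quasi-monomial valuations on $E$. This correspondence preserves log discrepancies, and $S(u)/N$ is the expected vanishing order of $L$ in the sense of \cite{BJ20}. Therefore
\begin{equation}\label{eq:theta}
\theta(C,\Delta)\coloneqq\inf_u\frac{A_\Delta(u)}{S(u)}=\frac{A_\Delta(\deg)}{N}\,\delta(E,\Delta_E),
\end{equation}
where $u$ runs over the nontrivial normalized valuations.

\begin{definition}
A klt cone $(C,\Delta)$ is \emph{$\theta$-semistable} if $A_\Delta(u)\ge\theta S(u)$ for every valuation $u$. Equivalently, $(E,\Delta_E)$ is K-semistable and $A_\Delta(\deg)=\theta N$.
\end{definition}

We use the theory of optimal destabilization in the following form. A bar denotes an initial form.

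\begin{theorem}\label{thm:optimal}
Let $(C,\Delta)$ be a klt cone with $\theta\coloneqq\theta(C,\Delta)\le A_\Delta(\deg)/N$.
\begin{enumerate}[(a)]
\item The number $\theta$ is rational, and a rational valuation attains the infimum in \eqref{eq:theta}. For every $w$ attaining it, $\gr_wB$ is finitely generated.
\item Let $w$ be a rational valuation attaining the infimum. Then $\bar C=\Spec\gr_wB$ is a cone. There are $\gamma\in\QQ_{\ge0}$ and a homogeneous $h\in B$ with $w(h)=0$ such that $\big(\bar C,\sum c_j\Div(\bar h_j)+\gamma\Div(\bar h)\big)$ is klt and $\theta$-semistable.
\end{enumerate}
\end{theorem}

\begin{proof}
The hypothesis says that $\delta(E,\Delta_E)\le1$. Part (a) is \cite[Theorems~1.1 and~1.2]{LXZ22}. By \cite[Theorem~1.8]{LXZ22}, the pair $(C,\Delta+\gamma\Div(h))$ is $\theta$-semistable for a general $h$ of sufficiently divisible degree, where $\gamma\deg h=A_\Delta(\deg)-\theta N$. Since $w(h)=0$, the valuation $w$ computes the threshold of this pair. It therefore induces a special test configuration of the quotient with Futaki invariant zero \cite[Theorem~4.1]{BX19}. The central fiber is K-semistable by \cite[Lemma~3.1]{LWX21}.

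The spectrum of the Rees algebra of $w$ is the cone over this test configuration, so it is plt along $\bar C$. Thus $\bar C$ is normal and the limit pair is klt. The canonical class of the total space is trivial away from the principal prime divisor $\bar C$. So it is trivial, and $\omega_{\bar C}$ is free.
\end{proof}

\subsection{Adjunction}

The next lemma extends a stability inequality from a hypersurface to its ambient cone.

\begin{lemma}\label{lem:adjunction}
Let $(C,\Delta)$ be a cone with a boundary, and let $f\in B_M$. Assume that $C'=\Spec B/(f)$ is a cone not contained in the support of $\Delta$, and that $(C',\Delta'=\Delta|_{C'})$ is klt. Let $0<\theta\le M$ be rational, with $A_{\Delta'}(v)\ge\theta S(v)$ for all valuations $v\ge0$ on $C'$. Then
\[A_\Delta(w)-\Big(1-\frac\theta M\Big)w(f)\ge\theta S(w)\]
for all valuations $w\ge0$ on $C$. If $(C',\Delta')$ is $\theta$-semistable, then so is $(C,\Delta+(1-\theta/M)C')$.
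\end{lemma}

\begin{proof}
For sufficiently divisible $m$, choose a basis $f^{e_j}g_j$ of $B_m$ adapted to both $w$ and $\ord_{C'}$, with $f\nmid g_j$. Put
\[D_m=\frac{N}{m\dim B_m}\sum_j\Div(g_j).\]
Then $w(D_m)\to S(w)-w(f)/M$ and $\deg(D_m)\to N-1$. The $g_j$ with $e_j=e$ restrict to a basis of $(B/(f))_{m-eM}$.

By \cite[Corollary~3.6]{BJ20}, the average of $v$ on any basis in degree $r$ is at most $(1+o(1))\,rS(v)/(N-1)$ as $r\to\infty$, uniformly in $v\ge0$. Degrees that are not sufficiently divisible are handled by multiplying the basis by one of finitely many fixed elements. The same device shows that bounded degrees contribute $O(S(v))$. Hence $v(D_m|_{C'})\le(1+o(1))S(v)$ uniformly in $v$.

So for $\theta'<\theta$ and $m\gg0$, the pair $(C',\Delta'+\theta'D_m|_{C'})$ is lc. By inversion of adjunction \cite{Kaw07}, $(C,\Delta+C'+\theta'D_m)$ is lc near the vertex, hence everywhere. Thus $A_\Delta(w)\ge w(f)+\theta'w(D_m)$, and the inequality follows in the limit. If equality holds for $v=\deg$, then it holds for $w=\deg$. This gives the last assertion.
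\end{proof}

\section{Slopes of foliations and finite covers}

In this section, we bound the slope of a foliation that is tangent to the boundary of a semistable cone.

For a finitely generated graded torsion-free $B$-module $\cK$ of rank $r>0$, put
\[\mu(\cK)=\frac{c_1(\cK)\cdot L^{N-2}}{r\,L^{N-1}},\]
computed on the stack $[(C\setminus\{0\})/\Gm]$. A free module generated in degree $-a$ has slope $a$. The slope can be read from Hilbert series: $H_\cK(e^{-x})/H_B(e^{-x})=r(1+\mu(\cK)x+O(x^2))$. So it is unchanged under flat graded extensions of $B$.

\begin{proposition}\label{prop:slope}
Let $(C,\sum c_j\Div(h_j))$ be a $\theta$-semistable cone with nonzero boundary. If a nonzero graded submodule $\cK\subset\Der_\CC(B)$ annihilates every $h_j$, then $\mu(\cK)\le\theta$.
\end{proposition}

\begin{proof}
We first remove the boundary. Write it as $\frac{\kappa}{\deg h}\Div(h)$, where $h$ is a monomial in the $h_j$. Choose a large integer $m$ such that $M=m(m\theta-\kappa)$ is a multiple of $\deg h$. Replacing $h$ by a power, we may assume that $\deg h=M$. Consider
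\[C_1=\Spec B[t_0,\dots,t_m]/(t_0+\dots+t_m-h),\qquad\deg t_i=M,\]
and let $T_i=\Div(t_i)$. For each $j$, applying Lemma~\ref{lem:adjunction} $m$ times shows that $C_1$ is $\theta$-semistable with the boundary
\[\frac\kappa MT_j+\Big(1-\frac\theta M\Big)\sum_{i\ne j}T_i.\]
The average of these boundaries over $j$ is $(1-1/m)\sum_iT_i$, which is therefore $\theta$-semistable as well.

The substitution $t_i=z_i^m$ defines a finite crepant cover of this last pair by
\[C_2=\Spec B[z_0,\dots,z_m]/(z_0^m+\dots+z_m^m-h),\]
with zero boundary. K-semistability is preserved under such covers, by \cite[Theorem~1.2]{LZ22} or \cite[Theorem~4.1]{Liu26}. So $C_2$ is $\theta$-semistable.

Now adjoin $r\ge2$ variables of degree $\theta$. By Lemma~\ref{lem:adjunction}, we obtain a $\theta$-semistable cone $C_3$, of some dimension $N_3$, whose volume form has degree $\theta N_3$. An element of $\Gm$ that fixes a divisor pointwise must act trivially on the new variables. It then preserves the volume form, so it is the identity. Hence the quotient $E_3$ has no orbifold divisor. It is a K-semistable $\QQ$-Fano variety of dimension $N_3-1$ with $-K_{E_3}\sim_\QQ\theta N_3L$.

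The tangent sheaf of such a variety is slope semistable. In the K-polystable case, this is \cite[Theorem~A]{DGP24} combined with \cite[Theorem~1.6]{LXZ22}. The general case follows because a destabilizing subsheaf specializes to one on the K-polystable degeneration \cite{LWX21}.

Since $\cK$ annihilates $h$, its elements extend to derivations on $C_3$ that annihilate all the added variables. The Euler field does not lie in their generic span. So $\cK$ induces a subsheaf of $T_{E_3}$ of the same rank and slope, and
\[\mu(\cK)\le\frac{\theta N_3}{N_3-1}.\]
Letting $r\to\infty$ finishes the proof.
\end{proof}

\section{Thickening of valuations}

In this section, we fix a cone $C=\Spec B$ and commuting homogeneous derivations $\partial_1,\dots,\partial_k$ of $B$ of negative degrees. They are locally nilpotent. They generate an action of $\Ga^k$, which preserves $\Omega$ because all units of $B$ are constant.

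\subsection{Log discrepancies}

For a valuation $u$ and $t\in\RR$, define the \emph{thickening of $u$ at level $t$} by
\[u_t(g)=\min_{\beta\in\NN^k}\big(u(\partial^\beta g)-t|\beta|\big),\qquad g\in B.\]
Clearly $u_t\le u$ and $u_t(\partial_ig)\ge u_t(g)+t$. For $J\subset\{1,\dots,k\}$, let $\iota_J$ be contraction with the $\partial_i$ for $i\in J$. Put
\[\nu_u(J)=u(\iota_J\Omega)-u(\Omega),\qquad o_J(g)=\max\{|\beta|:\beta\in\NN^J,\ \partial^\beta g\ne0\}.\]
We write $o=o_{\{1,\dots,k\}}$. Note that $-o_J$ is the thickening of the trivial valuation at level $1$ along $J$. Computing in an Abhyankar basis and using $u(dg)\ge u(g)$, we get
\begin{equation}\label{eq:nu}
\nu_u(\{i\})=\nu_u(\partial_i),\qquad\text{where}\quad\nu_u(\zeta)\coloneqq\inf_{g\ne0}\big(u(\zeta g)-u(g)\big).
\end{equation}

\begin{lemma}\label{lem:thicken}
\begin{enumerate}[(a)]
\item The function $u_t$ is a valuation, and
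\[A(u_t)=A(u)-\max_J\big(t|J|-\nu_u(J)\big).\]
\item If $t<t'$ and $J$ attains the maximum at level $t'$, then $u_{t'}\ge u_t-(t'-t)\,o_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma\colon C\times\Ga^k\to C$ be the action, so that $\sigma^*g=\sum_\beta\partial^\beta g\cdot z^\beta/\beta!$. Let $\tilde u$ be the monomial extension of $u$ with $\tilde u(z_i)=-t$. Then $u_t=\tilde u\circ\sigma^*$. So $u_t$ is the restriction of a quasi-monomial valuation to a subfield, and is quasi-monomial. An Abhyankar basis for $u_t$ extends to one for $\tilde u$, hence $A(u_t)=\tilde u(\sigma^*\Omega)$. Since $\sigma^*\Omega=\sum_J\pm\,dz_J\wedge\iota_J\Omega$, part (a) follows.

For (b), let $u'$ be the thickening of $u$ at level $t'$ along $J$ only. By (a) and the choice of $J$, we have $A(u')=A(u_{t'})$. Also $(u')_{t'}=u_{t'}$. Applying (a) to $u'$, we get $\nu_{u'}(\partial_i)\ge t'$ for every $i$, so $u'=u_{t'}$. For $\beta\in\NN^J$, we have $u(\partial^\beta g)\ge u_t(g)+t|\beta|$. This gives (b).
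\end{proof}

\subsection{The spread of a thickened valuation}

We now show that a valuation which is raised by every $\partial_i$ cannot have a concentrated law.

\begin{lemma}\label{lem:spread}
Assume that $\partial_1,\dots,\partial_k$ are linearly independent over $\CC(C)$, and that $\partial_i$ has degree $-e_i$ with $e_i\ge e\ge1$.
\begin{enumerate}[(a)]
\item The law of $o_J$ is stochastically dominated by that of $\Gamma_{|J|}/e$.
\end{enumerate}
Let $u$ be a valuation with $\nu_u(\partial_i)\ge t>0$ for all $i$.
\begin{enumerate}[(a),resume]
\item If $u\ge0$, then $t\,\EE o\le k\,S(u)$.
\item If $\EE(k-o)_+\le\chi$ with $0<\chi\le k$, then for every $\lambda\in\RR$,
\[\EE|u-\lambda|\ge\frac{t\,(k-\chi)^2}{4k\chi}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The field $\CC(C)$ is generated over the field of invariants by $k$ elements on which the $\partial_i$ act as partial derivatives. Choose a valuation $\mathfrak v_0$ of maximal rank $N-k$ on the field of invariants, whose first component is the degree. For homogeneous $g\in B$, let $\beta(g)$ be the largest $\beta$ in the degree-lexicographic order with $\partial^\beta g\ne0$. Then $\partial^{\beta(g)}g$ is invariant, and
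\[\mathfrak v(g)=\big(\beta(g),\,\mathfrak v_0(\partial^{\beta(g)}g)\big)\]
defines a valuation of maximal rank with one-dimensional leaves. Let $\Sigma\subset\RR^k_{\ge0}\times\RR^{N-k}$ be its Okounkov cone \cite{KK12}, with coordinates $(\beta,\gamma)$. On $\Sigma$ we have $o=|\beta|$ and $\deg=r+\gamma_1$, where $r=\sum e_i\beta_i$. Let $G$ be the concave transform of $u$.

If $\alpha\le\beta(g)$ componentwise, then
\[\mathfrak v(\partial^\alpha g)=\mathfrak v(g)-(\alpha,0),\qquad u(\partial^\alpha g)\ge u(g)+t|\alpha|.\]
We apply this to powers of $g$. It shows that $\Sigma$ meets each ray $\{(\tau\beta,\gamma):\tau\ge0\}$ in an initial segment, and that $G+t\,o$ is nonincreasing on this segment.

Now condition on the ray. Then $r$ has a density $p(r)$ proportional to $r^{k-1}e^{-r}$ on an interval $(0,r_0)$ with $r_0\le\infty$. Also $o=\kappa r$ for a constant $0<\kappa\le1/e$. This proves (a) for $J=\{1,\dots,k\}$, and the same argument applies to any subfamily.

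If $G\ge0$, then $r_0<\infty$ and $G\ge t\kappa(r_0-r)$ on the ray. The conditional mean of $r$ is at most $kr_0/(k+1)$. So the conditional mean of $r_0-r$ is at least $1/k$ times that of $r$. Averaging over rays gives (b).

For (c), the identity $(rp)'=(k-r)p$ gives
\[r\,p(r)=\int_0^r(k-x)p(x)\,dx\le\EE\big[(k-o)_+\mid\text{ray}\big].\]
For $R>0$, the set $\Sigma_R=\{|G-\lambda|\le R\}$ meets the ray in an interval of $r$-length at most $2R/(t\kappa)$. Integrating $\kappa rp(r)$ over this interval and averaging over rays, we obtain $\EE[o\,\mathbf 1_{\Sigma_R}]\le2R\chi/t$. As $o\ge k-(k-o)_+$, it follows that
\[\Pr(\Sigma_R)\le\frac\chi k\Big(1+\frac{2R}t\Big).\]
Part (c) now follows from $\EE|u-\lambda|=\int_0^\infty(1-\Pr(\Sigma_R))\,dR$.
\end{proof}

\section{Degenerating the ambient space}\label{sec:ambient}

In this section, we assume that Theorem~\ref{thm:precise} fails, and construct the degeneration that will give a contradiction.

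By \eqref{eq:theta}, the assumption means that $\theta\coloneqq\theta(Y,0)\le\theta_0\le I/n$. The number $\theta$ is rational by Theorem~\ref{thm:optimal}. Condition \eqref{eq:condition} also holds for $\theta$, because $(a_n-\theta)/(a_0-\theta)$ is nondecreasing in $\theta$. We divide all degrees by $\theta$, so that from now on $\theta=1<a_0$ and $I\ge n$. Put
\[\epsilon=1-\frac1{a_0},\qquad c=1-\frac1d,\qquad s=d-a_n.\]
Then \eqref{eq:condition} gives
\begin{equation}\label{eq:numbers}
a_n-1\le\frac{\epsilon s}{25},\qquad s\ge25a_n>25,
\end{equation}
where the second statement follows from the first and $\epsilon\le1-1/a_n$.

Let $P=\CC[x_0,\dots,x_n]$ and $V=\Spec P$. Since $I\ge n$, the inequality $A(v)\ge S(v)$ holds for all valuations $v\ge0$ on $Y$. Lemma~\ref{lem:adjunction} then gives
\[\Phi(w)\coloneqq A(w)-c\,w(F)-S(w)\ge0\]
for all valuations $w\ge0$ on $V$. Let $\cM$ be the set of normalized valuations on $V$ with $\Phi(w)=0$ and $w(F)>0$.

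\begin{lemma}\label{lem:exists}
There is a rational $w\in\cM$ with $A(w)>w(F)$.
\end{lemma}

\begin{proof}
Choose a nontrivial rational normalized valuation $v$ on $Y$ with $A(v)=S(v)$. Choose finitely many homogeneous $g_j\in P\setminus(F)$, including the coordinates, whose initial forms generate $\gr_v\cO(Y)$.

The composite of $\ord_Y$ with $v$ is monomial on an equivariant log smooth model of $V$. Replace its lexicographic weights by rational ones. For rational $D\gg0$, this gives a valuation $w$ with $w(F)=D$ and $w(g_j)=v(g_j|_Y)$ for all $j$. It is normalized, and $A(w)=A(v)+D$ by adjunction.

The ring $\cO(Y)$ has a basis adapted to $v$ that consists of monomials in the $g_j$. Multiplying these by powers of $F$ gives a basis of $P$. By (L1), we get $S(w)\ge S(v)+D/d$. Hence $\Phi(w)\le0$, and $w\in\cM$.
\end{proof}

In particular $\theta(V,cY)=1$. Since $A_{cY}(\deg)=I+1\ge\dim V$, Theorem~\ref{thm:optimal} applies to $(V,cY)$ and to every element of $\cM$.

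For a rational $w\in\cM$, let $B=\gr_wP$. Let $B^0\subset B$ be the part of $w$-weight zero, which is the quotient of $P$ by the prime ideal $\{w>0\}$. Let $\fy\subset B$ be the ideal generated by the elements of positive degree in $B^0$. It is nonzero because $w$ is normalized. By Theorem~\ref{thm:optimal}(b), the pair
\begin{equation}\label{eq:pair}
\big(\Spec B,\ c\Div(\bar F)+\gamma\Div(\bar h)\big)
\end{equation}
is klt and $1$-semistable for some $\gamma\ge0$ and $\bar h\in B^0$. Consequently,
\begin{equation}\label{eq:test}
A(u)-c\,u(\bar F)\ge S(u)\quad\text{for every valuation $u$ on $\Spec B$ with $u|_{B^0}\ge0$.}
\end{equation}

Let $q_i\in B^0$ be the class of $\partial F/\partial x_i$. Since the singularity of $Y$ is isolated,
\begin{equation}\label{eq:radical}
V(q_0,\dots,q_n)=V(\fy).
\end{equation}
Put $\rho=-\min_i\nu_w(\partial/\partial x_i)$. Some $q_i$ is nonzero, so $\rho\ge w(F)>0$. Each $\partial/\partial x_i$ induces a derivation $\xi_i$ of $B$, possibly zero, which lowers the $w$-weight by $\rho$ and the degree by $a_i$. The $\xi_i$ commute, annihilate $B^0$, and are not all zero.

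Let $k$ be the rank of the module generated by the $\xi_i$. Choose $\partial_1,\dots,\partial_k$ among them that are linearly independent over the fraction field. All thickenings on $\Spec B$ will be taken along these derivations.

\begin{lemma}\label{lem:flow}
We have $w(F)=\rho$ and $\xi_i\bar F=q_i$. Moreover,
\[k\epsilon\le k-\EE o<1.\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:thicken}(a) gives $A(-o)=-k$. So \eqref{eq:test} gives $k-\EE o\le c\,o(\bar F)$. Lemma~\ref{lem:spread}(a) gives $k-\EE o\ge k\epsilon>0$. Hence some $\xi_i\bar F$ is nonzero, which forces $w(F)\ge\rho$. Thus $w(F)=\rho$, $\xi_i\bar F=q_i$ and $o(\bar F)=1$.
\end{proof}

We say that $w$ is \emph{split} if there is a derivation $\zeta$ of $B$ with $\xi_i=q_i\zeta$ for all $i$.

\begin{proposition}\label{prop:nonsplit}
There is a rational $w\in\cM$ that is not split.
\end{proposition}

\begin{proof}
Start with $w$ as in Lemma~\ref{lem:exists}, so that $A(w)>\rho$. For $0\le t\le\rho$, let
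\[w^t(g)=\min_{\beta\in\NN^{n+1}}\big(w(\partial_x^\beta g)+t|\beta|\big)\]
be its thickening at level $-t$ along all coordinate vector fields. Then $w^\rho=w$, and $w^0$ is trivial. Each $w^t$ is normalized and has $w^t(F)=t$. The function $S(w^t)$ is continuous, since $|w^t(g)-w^{t'}(g)|\le|t-t'|\deg g$. By Lemma~\ref{lem:thicken}(a), the function $A(w^t)$ is continuous and piecewise affine with rational coefficients. Therefore the set
\[T=\{t\in(0,\rho]:w^t\in\cM,\ A(w^t)=A(w)-\rho+t\}\]
is closed and contains $\rho$. It is bounded away from zero because $A(w^0)=0$. Let $t=\min T$.

Suppose that $t$ is irrational. By Theorem~\ref{thm:optimal}(a), there are finitely many homogeneous $g_j\in P$ whose initial forms generate $\gr_{w^t}P$. The standard monomials in the $g_j$, for some term order, form a basis adapted to $w^t$. For $t'$ near $t$, the values $w^{t'}(g_j)$ are affine in $t'$, and $A(w^{t'})=A(w)-\rho+t'$. By (L1), $\Phi(w^{t'})$ is bounded above near $t$ by an affine function that vanishes at $t$. As $\Phi\ge0$, both vanish near $t$. This contradicts the minimality of $t$.

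So $w^t$ is rational. Suppose that it is split. Then $\zeta$ has degree $-d$, so it is locally nilpotent, and $\zeta\bar F=1$. Hence $\gr_{w^t}P=(\ker\zeta)[\bar F]$. Lift finitely many bihomogeneous generators of $\ker\zeta$ to homogeneous $g_j\in P$. Their initial forms are killed by all $\xi_i$, so $w^{t'}(g_j)=w^t(g_j)$ for $t'<t$ close to $t$. By (L1) and Lemma~\ref{lem:thicken}(a),
\[S(w^{t'})\ge S(w^t)-\frac{t-t'}d,\qquad A(w^{t'})\le A(w^t)-(t-t').\]
Thus $0\le\Phi(w^{t'})\le(t-t')(-1+c+1/d)=0$, and both inequalities are equalities. So $t'\in T$, again a contradiction. Hence $w^t$ is not split.
\end{proof}

\section{The stability criterion}

In this section, we prove the results of the introduction. We keep the assumptions of Section~\ref{sec:ambient}, and fix $w$ as in Proposition~\ref{prop:nonsplit}. We will rule out every value of $k$.

\subsection{Orbits of dimension one}

\begin{lemma}\label{lem:rank-one}
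We have $k\ge2$.
\end{lemma}

\begin{proof}
Suppose that $k=1$. Then $\xi_i=q_i\zeta$ for a rational derivation $\zeta$ of degree $-d$. By \eqref{eq:radical}, it is regular outside $V(\fy)$. For each prime divisor $W\subset V(\fy)$, put
\[m_W=-\nu_{\ord_W}(\zeta),\qquad\tau_W=\min\{\ord_W(\bar x_j)/a_j:w(x_j)=0\}\ge1/a_n.\]
Since $B$ is normal and $w$ is not split, some $m_W$ is at least $1$. Choose $W$ maximizing $\kappa=m_W/\tau_W$, and let $u=\ord_W$. By (L3), $S(u)\ge\tau_W$.

Write $\partial_1=q\zeta$, and thicken $u$ at level $t=u(q)$. We have $\nu_u(\partial_1)=t-m_W$. Hence $A(u_t)=1-m_W$ and $u_t\ge u-m_W\,o$. Moreover $u_t(\bar F)\ge0$, and $u_t=u$ on $B^0$. So \eqref{eq:test} and (L2) give
\begin{equation}\label{eq:rank-one}
m_W(1-\EE o)\le1-\tau_W.
\end{equation}
As $1-\EE o\ge\epsilon$, it follows from \eqref{eq:numbers} that $\kappa\le(a_n-1)/\epsilon\le s/25$.

Now pick $j$ with $w(x_j)=0$. By the choice of $\kappa$, the derivation $\bar x_j^{\lceil\kappa/a_j\rceil}\zeta$ has no poles. It has the same order function $o$ as $\partial_1$, and its degree is at most $\kappa-s<-a_n$. Lemma~\ref{lem:spread}(a) gives $\EE o<1/a_n\le\tau_W$. This contradicts \eqref{eq:rank-one}, since $m_W\ge1$.
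\end{proof}

\subsection{A valuation along the zeros of the gradient}

Let $\ell$ be the codimension of $V(\fy)$ in $\Spec B$.

\begin{lemma}\label{lem:codim}
We have $\ell\le k$.
\end{lemma}

\begin{proof}
Suppose that $\ell>k$. Let $\cD\subset\Der_\CC(B)$ be the module generated by the $\xi_i$. Evaluation on $\bar F$ is a map $\cD\to B(d)$, which is surjective outside $V(\fy)$ by \eqref{eq:radical}. Its kernel $\cK$ has rank $k-1>0$, and
\begin{equation}\label{eq:slopes}
k\mu(\cD)=(k-1)\mu(\cK)+d.
\end{equation}
The module $\cK$ annihilates $\bar F$ and $\bar h$. Applying Proposition~\ref{prop:slope} to the pair \eqref{eq:pair}, we get $\mu(\cK)\le1<a_0$.

Adjoin roots of homogeneous generators of $B$, to obtain a finite graded extension $B^\sharp$ that is a domain generated in a single degree. A general linear section of $\Proj B^\sharp$ of dimension $k$ misses the preimage of $V(\fy)$. On a suitable resolution $Z$ of this section, the pullback of $\cD(-a_0)$ modulo torsion is a vector bundle $\cE$ of rank $k$. It is a quotient of $\bigoplus\cO(a_i-a_0)$, so it is globally generated. It surjects onto the nef and big line bundle $H=\cO(d-a_0)$. Put $b_j=c_j(\cE)\cdot H^{k-j}$. Then
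\begin{equation}\label{eq:chern}
\sum_{j=0}^k(-1)^jb_j=c_k(\cE^\vee\otimes H)=0.
\end{equation}

Choose a surjection $\cO_Z^r\to\cE$ with $r>k$. The lines in its kernel form a subvariety of $Z\times\PP^{r-1}$. On this subvariety, $b_j$ is the intersection number of $H^{k-j}$ with the complementary power of the hyperplane class of $\PP^{r-1}$. By the Khovanskii--Teissier inequalities \cite[Section~1.6]{Laz04}, the sequence $(b_j)$ is nonnegative and log-concave, without internal zeros. If $b_1<b_0$, it is nonincreasing, and the sum in \eqref{eq:chern} is positive. Hence $b_1\ge b_0$.

A general curve section avoids the locus where $\cD$ is not locally free. So $b_1\ge b_0$ means that $k(\mu(\cD)-a_0)\ge d-a_0$. By \eqref{eq:slopes}, this says that $\mu(\cK)\ge a_0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:rees}
There is a valuation $u\ge0$ on $\Spec B$ such that
\begin{enumerate}[(a)]
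\item $u(y)\ge\deg y$ for all homogeneous $y\in B^0$, and $\nu_u(\partial_i)\ge0$ for all $i$;
\item the law of $u$ stochastically dominates that of $\Gamma_\ell$; and
\item $A(u)\le\ell a_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a component of $V(\fy)$ of codimension $\ell$. Let $M$ be a common multiple of the weights, and take general $y_1,\dots,y_\ell\in B^0$ of degree $M$. They form a regular sequence, because $B$ is klt and hence Cohen--Macaulay. In the local ring $\cO_W$, they generate a reduction of the ideal generated by $B^0_M$.

Let $u$ be a Rees valuation of the parameter ideal $(y_1,\dots,y_\ell)\cO_W$, scaled so that $u(y_j)=M$ for all $j$. The initial forms of the $y_j$ are algebraically independent over $\CC(W)$. There are finitely many such valuations, so $u$ is invariant under the connected groups $\Gm$ and $\Ga^k$. This and the reduction property give (a). Part (b) follows from (L3).

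By (a), the initial forms of the $y_j$ are polynomials in the initial forms of those $\bar x_i\in B^0$ with $u(\bar x_i)=a_i$. So $\ell$ of these coordinates have initial forms that are algebraically independent over $\CC(W)$. Complete them by elements of $B$ that restrict to a transcendence basis of $\CC(W)$. We obtain an Abhyankar basis $g_0,\dots,g_n\in B$ with $\sum u(g_i)\le\ell a_n$. The form $dg_0\wedge\dots\wedge dg_n$ lies in $B\Omega$ and has value $\sum u(g_i)$. This proves (c).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
Take $u$ as in Lemma~\ref{lem:rees}, and consider its thickenings $u_t$ for $0\le t\le s$. We have $u_0=u$. Put $\eta=A(u)-A(u_s)$. By Lemma~\ref{lem:thicken}, we can divide $[0,s]$ into intervals $[t_{j-1},t_j]$, of lengths $l_j$, and choose subsets $J_j$ such that
\begin{equation}\label{eq:steps}
\eta=\sum_jl_j|J_j|,\qquad u_{t_j}\ge u_{t_{j-1}}-l_j\,o_{J_j}.
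\end{equation}

Since $u(q_i)\ge d-a_i\ge s$, we have $u_s(\bar F)\ge0$. Also $u_s=u$ on $B^0$. So \eqref{eq:test} applies to $u_s$. Combining it with \eqref{eq:steps}, (L2) and Lemma~\ref{lem:spread}(a), we obtain
\begin{equation}\label{eq:budget}
S(u)-\frac\eta{a_0}\le S(u_s)\le A(u_s)\le\ell a_n-\eta.
\end{equation}
We know that $S(u)\ge\ell$, $\ell\le k$ and $k\epsilon<1$. Hence \eqref{eq:numbers} and \eqref{eq:budget} give
\begin{equation}\label{eq:bounds}
\eta\le\frac{ks}{25},\qquad\ell(a_n-1)\le\frac s{25},\qquad S(u)\le\ell a_n\le\frac{(k+1)s}{25}.
\end{equation}

\emph{Case 1: $2\le k\le11$.} By Lemma~\ref{lem:thicken}(a), we have $\nu_u(\partial_i)\ge s-\eta\ge(25-k)s/25$ for all $i$. Lemma~\ref{lem:flow} gives $\EE o>k-1$. So Lemma~\ref{lem:spread}(b) and \eqref{eq:bounds} give
\[(25-k)(k-1)\le k(k+1).\]
This says that $2k^2-25k+25\ge0$, which is false for $2\le k\le11$.

\emph{Case 2: $k\ge12$.} Put $x=\sqrt{k/2\pi}$ and $\lambda=\ell-\eta$. By \eqref{eq:gamma}, Lemma~\ref{lem:rees}(b) and Lemma~\ref{lem:spread}(a),
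\[\EE(\ell-u)_+\le x,\qquad\EE(o_J-|J|)_+\le\sqrt{|J|/2\pi}.\]
We apply (L2) to each step in \eqref{eq:steps}, and then use the Cauchy--Schwarz inequality:
\[\EE(\lambda-u_s)_+\le x+\sum_jl_j\sqrt{\frac{|J_j|}{2\pi}}\le x+\sqrt{\frac{s\eta}{2\pi}}\le\frac{sx}{25}+\frac{sx}5.\]
By \eqref{eq:budget} and \eqref{eq:bounds}, we also have $S(u_s)-\lambda\le s/25$. Therefore
\begin{equation}\label{eq:upper}
\frac{\EE|u_s-\lambda|}{sx}=\frac{2\,\EE(\lambda-u_s)_++S(u_s)-\lambda}{sx}\le\frac{12}{25}+\frac1{25x}<0.51.
\end{equation}

On the other hand, $\nu_{u_s}(\partial_i)\ge s$ for all $i$, and
\[\EE(k-o)_+=(k-\EE o)+\EE(o-k)_+\le1+x.\]
Lemma~\ref{lem:spread}(c) with $\chi=1+x$ and $k=2\pi x^2$ gives
\[\frac{\EE|u_s-\lambda|}{sx}\ge\Big(1-\frac{1+x}{2\pi x^2}\Big)^2\frac{\pi x}{2(1+x)}.\]
The right-hand side increases with $k$, and exceeds $0.58$ at $k=12$. This contradicts \eqref{eq:upper}.

By Lemma~\ref{lem:rank-one}, no case remains. So $\delta(X,\Delta_X)>n\theta_0/I$. Under \eqref{eq:stable} we may take $\theta_0=I/n$. Then $\delta(X,\Delta_X)>1$, and $(X,\Delta_X)$ is K-stable by \cite{BJ20}.
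\end{proof}

From now on, the degrees are again the original ones.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $0<\theta_0\le(1-26a_n/d)a_0$, then $d>26a_n$, and
\[(d-a_n)(a_0-\theta_0)\ge26a_0a_n\Big(1-\frac{a_n}d\Big)\ge25a_0a_n.\]
So \eqref{eq:condition} holds. The lower bound for $\delta$ is trivial when $d\le26a_n$. Otherwise, it follows from Theorem~\ref{thm:precise} with $\theta_0=\min\{I/n,(1-26a_n/d)a_0\}$. It implies the assertion about K-stability.

The upper bound is the algebraic form of the Lichnerowicz bound. If $W$ is a component of $\Div(x_0)$ on $Y$, then $A(\ord_W)=1$, and $S(\ord_W)\ge1/a_0$ by (L3). Now apply \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
Since $(X,\Delta_X)$ is K-stable, the cone $Y$ is K-polystable \cite{LWX21}. So it carries a Ricci-flat K\"ahler cone metric by \cite{CS19}. The weighted blow-up of $\{F+G=0\}$ extracts a Koll\'ar component isomorphic to $(X,\Delta_X)$. As this component is K-semistable, it minimizes the normalized volume \cite[Theorem~1.2]{LX20}. The corresponding weight valuation has log discrepancy $I$ and volume $d/(a_0\cdots a_n)$.
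\end{proof}

Finally, we show that the error terms have the right order. For earlier K-unstable weighted hypersurfaces of this kind, see \cite{CFST26}.

\begin{example}\label{ex:sharp}
Let $m,a\ge2$ and $d=ma+1$. Take the weights $(1,\dots,1,a)$ and
\[F=x_0x_n^m+x_0^d+x_1^d+\dots+x_{n-1}^d.\]
The singularity is isolated, and $I=n-(m-1)a-1$. Give $x_0$ weight $m$, $x_n$ weight $-1$, and the other variables weight $0$. The initial form $F-x_0^d$ is irreducible of weight $0$. So these weights define a valuation $u$ on $Y$ with $A(u)=m-1$ and $S(u)=m-1/a$. Hence $(X,\Delta_X)$ is not K-semistable if
\[\frac In>\frac{(m-1)a}{ma-1},\qquad\text{that is, if}\qquad a_0(na_n-I)>(d-a_0)(na_0-I).\]
This should be compared with \eqref{eq:stable}.

Fix $m$, and for each $a$ take the least $n$ for which this inequality holds. As $a\to\infty$, we have $I/(na_0)\to1-1/m$ and $a_n/d\to1/m$. So for every $m$, these examples show that Theorem~\ref{thm:main} fails if $26$ is replaced by a constant less than $1$.
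\end{example}

\end{document}
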